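# Optimal partial regularity at the free boundary for mass-minimizing currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a smooth Riemannian manifold with boundary and $T$ an $m$-dimensional integer rectifiable current which minimizes mass while its boundary is free to move in $\partial\Sigma$. We prove that, in every codimension, the singular points of $T$ on $\partial\Sigma$ form a set of Hausdorff dimension at most $m-3$, and that there are none if $m=2$. The bound is sharp. To our knowledge, for a general $\Sigma$, estimates of this kind were available only for hypersurfaces. It follows that

- Almgren's partial regularity theorem holds up to the boundary for least mass representatives of relative homology classes, with no convexity assumption on $\partial\Sigma$;
- two-dimensional representatives have finite topology and are smoothly embedded near $\partial\Sigma$.

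## 1. Introduction

Let $\Sigma$ be a compact smooth Riemannian manifold of dimension $m+n$ with nonempty boundary. By the theory of Federer and Fleming ([FF], [Fe, 5.1.6]), each class in $H_m(\Sigma,\partial\Sigma;\mathbb Z)$ contains an integer rectifiable current $T$ of least mass. The boundary of $T$ is only required to lie in $\partial\Sigma$.

Away from $\partial\Sigma$ the regularity of $T$ is well understood. For $n=1$ the singular set has dimension at most $m-7$. For $n\ge2$ it has dimension at most $m-2$, by Almgren's theorem [Al], revisited by De Lellis and Spadaro [DS1–DS4]. It is discrete for $m=2$ [Ch, DSS] and rectifiable in general [DMS, KW]. This paper concerns the points of $\partial\Sigma$.

**Definition 1.1.** A point $p\in\operatorname{spt}T\cap\partial\Sigma$ is *regular* if, near $p$, $\operatorname{spt}T$ is a smooth embedded $m$-dimensional submanifold $M$ with $\partial M=M\cap\partial\Sigma$ which meets $\partial\Sigma$ orthogonally. The remaining points of $\operatorname{spt}T\cap\partial\Sigma$ form the closed set $\operatorname{Sing}_b(T)$.

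Near a regular point $T$ is an integer multiple of $[\![M]\!]$. Any point of $\partial\Sigma$ where interior singularities accumulate belongs to $\operatorname{Sing}_b(T)$.

Grüter and Jost [GJ] extended Allard's theorem to free boundaries. This gives regularity, in any codimension, where a tangent cone is a half-plane of multiplicity one. For $n=1$ one can reduce to multiplicity one, and Grüter [Gr] obtained the bound $\dim\operatorname{Sing}_b(T)\le m-7$. The theory of hypersurfaces has since been extended to polyhedral domains [EL] and to stable hypersurfaces [BLPS]. See also [DM] for the rectifiability of the free boundary of varifolds.

For $n\ge2$ there is no such reduction, because of branch points. One can reflect $T$ across $\partial\Sigma$, but the doubled metric is only Lipschitz unless $\partial\Sigma$ is totally geodesic. Thus Almgren's theorem does not apply, even when $\Sigma$ is a Euclidean ball. As far as we know, the following question has remained open, also for $m=2$.

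**Question 1.2.** In codimension $n\ge2$, is $T$ regular at most points of its free boundary? How large can $\operatorname{Sing}_b(T)$ be?

Our answer is local, and we record its hypotheses separately.

**Assumption 1.3.** $\Sigma$ is a $C^\infty$ Riemannian manifold of dimension $m+n$ with $C^\infty$ boundary, $m\ge2$, $n\ge1$. $T$ is an $m$-dimensional integer rectifiable current with finite mass on compact subsets of $\Sigma$, $\|T\|(\partial\Sigma)=0$ and $\operatorname{spt}\partial T\subset\partial\Sigma$. Every point of $\Sigma$ has a precompact neighborhood $O$ such that
$$\|T\|(O)\le\|T+\partial W\|(O\setminus\partial\Sigma)\tag{1.1}$$
for all integral $(m+1)$-currents $W$ with compact support in $O$.

**Theorem 1.4.** *Under Assumption 1.3, $\operatorname{Sing}_b(T)$ is empty if $m=2$ and has Hausdorff dimension at most $m-3$ if $m\ge3$.*

The bound is attained for all $m\ge3$ and $n\ge2$.

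**Corollary 1.5.** *Let $\Sigma$ be compact and let $T$ have least mass in its class in $H_m(\Sigma,\partial\Sigma;\mathbb Z)$.*

*(a) $T$ is a smooth free boundary minimal submanifold, with integer multiplicities, outside a closed set of dimension at most $m-2$.*

*(b) If $m=2$, then $T$ has finitely many singular points, none of them on $\partial\Sigma$, and its regular part has finite topological type.*

This is very different from the fixed boundary problem. There, a two-dimensional minimizer with smooth boundary can have a boundary singular set of dimension one [DDHM].

Our strategy comes from the work of De Lellis, De Philippis, Hirsch and Massaccesi [DDHM] on that problem. They measure the current from a center manifold with boundary. To exclude infinite order of contact, they write Almgren's variational identities for a distorted distance $d$ whose gradient is tangent to the boundary. The inner variation along $d\nabla d/|\nabla d|^2$ then has no boundary term. The final blow-up is a nontrivial solution, with zero average, of a linear boundary problem. We follow this scheme and use the same vector field. Our linear problem is different, and our center manifolds are exact free boundary minimal surfaces which change with the scale.

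We borrow several other ideas.

- Measuring the distance to the best approximating minimal surface, and improving that surface by a Jacobi field, is due to Brena, De Lellis and Franceschini [BDF].
- Interior unique continuation from a fixed minimal surface was proved by Brena and Decio [BD].
- Section 5 adapts the higher integrability approach of [DS3].
- The treatment of Lipschitz coefficients in Section 7 goes back to [AKS, GL].
- The counting of scales in Section 8 is in the spirit of [CN].

We also mention the recent bound $m-1$ for the dimension of the interior singular set of Euclidean stationary integral varifolds [OAI], which we do not use.

Besides standard geometric measure theory and linear elliptic estimates, the proof of Theorem 1.4 uses only the theory of $Q$-valued maps [DS1, DS2] and the $BV$ estimate (5.1).

## 2. Consequences, outline of the proof and further questions

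### 2.1. Proof of Corollary 1.5 and sharpness

Removing the part of a current that lies in $\partial\Sigma$ does not change its relative class, so $T$ satisfies Assumption 1.3. Part (a) follows from Theorem 1.4 and Almgren's theorem. If $m=2$, then $T$ is regular in a neighborhood of $\partial\Sigma$. By [Ch, DSS] the interior singular points are isolated, and near each of them $T$ is a finite sum of branched disks. Compactness gives (b). ∎

For sharpness, take $\Sigma=\mathbb C^2\times\mathbb R^{m-3}\times[0,\infty)\times\mathbb R^{n-2}$ and
$$T=[\![\{z^2=w^3\}\times\mathbb R^{m-3}\times[0,\infty)\times\{0\}]\!].$$
This current is calibrated by the product of the Kähler form and the volume form of $\mathbb R^{m-3}\times[0,\infty)$. The calibration has a primitive which vanishes on $\partial\Sigma$, so (1.1) holds by Lemma 3.1 below. The set $\operatorname{Sing}_b(T)$ is a copy of $\mathbb R^{m-3}$.

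### 2.2. Outline of the proof of Theorem 1.4

**Doubling.** The reflected current minimizes mass for a Lipschitz metric. Each tangent cone is either a plane with multiplicity, or is invariant along at most $m-3$ boundary directions (Section 3).

**The linear problem.** Blow-ups at planar cones are even Dir-minimizing maps. If they are nontrivial and have zero average, their zeros on the hyperplane of symmetry form a set of dimension at most $m-3$ (Section 4).

**Approximation.** Seen from an exact minimal surface, the current almost minimizes its excess, with an error quadratic in the height $h$ over that surface. This yields a Lipschitz approximation with error $h^{2+\sigma_0}$, however small $h$ is compared with the curvature (Sections 5 and 6).

**Centering.** The minimal surface can be corrected so that it agrees with the average of the sheets up to an error of order $h^2$ (Section 6).

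**Finite order.** These superlinear errors are negligible on a range of radii where the height drops from $h$ to $h^{1+2\sigma}$. On such a range we prove a three spheres inequality. It follows that, at a singular point, the distance to the family of minimal surfaces vanishes to finite order (Section 7).

**Blow-up.** At a large proportion of scales the blow-up is therefore nontrivial, and a covering argument concludes (Section 8).

### 2.3. Further questions

We do not know whether $\operatorname{Sing}_b(T)$ is $(m-3)$-rectifiable, or discrete when $m=3$. One may also let the boundary move in a submanifold of higher codimension. There $m-2$ is the best bound one can hope for: the sum of the half-graphs $\{w=\pm z^2,\ \operatorname{Im}z\ge0\}$ minimizes with free boundary on $\mathbb R^2\subset\mathbb C^2$.

## 3. Doubling and tangent cones

Fix $p\in\operatorname{spt}T\cap\partial\Sigma$ and Fermi coordinates $z=(x,y)\in\mathbb R^m\times\mathbb R^n$, $x=(x',x_m)$, centered at $p$. Thus $x_m$ is the distance to $\partial\Sigma$, the metric $g$ is Euclidean at $0$, and $e_m$ is everywhere a unit vector orthogonal to the other coordinate vectors. Rotations of the variables $(x',y)$ preserve these properties, and we call them *admissible*.

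We write $B_r(x)$ and $\mathbf B_r(z)$ for open balls in $\mathbb R^m$ and $\mathbb R^{m+n}$, $B_r^+=B_r\cap\{x_m>0\}$, and $\mathbf p$ for the projection onto $\pi_0=\mathbb R^m\times\{0\}$. Masses are Euclidean unless they carry the subscript $g$.

Let $\iota$ be the reflection $x_m\mapsto-x_m$. Extend the coefficients of $g$ evenly in $x_m$. Then $g$ is Lipschitz and $\iota$ is an isometry. Set
$$\hat T=T-\iota_\sharp T,$$
and let $T_r$ be the dilation of $\hat T$ by the factor $1/r$.

**Lemma 3.1.** *Let $S$ be an integer rectifiable $m$-current of locally finite mass, with no boundary in $\{x_m>0\}$. Let $\beta$ be a $C^1$ $(m-1)$-form on $\{x_m\ge0\}$ whose pull-back to $\{x_m=0\}$ vanishes. If $S$ or $\beta$ has compact support, then $(S\llcorner\{x_m>0\})(d\beta)=0$.*

*Proof.* Test $\partial S$ with $\chi(jx_m)\beta$, where $\chi=0$ near $0$ and $\chi=1$ on $[1,\infty)$. Since $|dx_m\wedge\beta|\le Cx_m$, the term containing $\chi'$ is a bounded form supported in $\{0<x_m\le1/j\}$. Let $j\to\infty$. ∎

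**Proposition 3.2.** *In a small ball $O$ centered at $0$, $\hat T$ has no boundary, and*
$$\|\hat T\|_g(O\cap\{\pm x_m>0\})\le\|\hat T+Z\|_g(O\cap\{\pm x_m>0\})\tag{3.1}$$
*for every integral cycle $Z$ with compact support in $O$. In particular $\hat T$ minimizes the $g$-mass.*

*Proof.* For a test form $\alpha$ we have $\hat T(d\alpha)=T(d(\alpha-\iota^*\alpha))=0$, by Lemma 3.1. Write $Z=\partial W$ and push $W$ forward by the retraction $x_m\mapsto\max\{x_m,0\}$. The boundary of the new current agrees with $Z$ in $\{x_m>0\}$, so (1.1) gives (3.1) with the plus sign. The other sign follows by symmetry. ∎

For $z$ near $0$, let $\mathfrak m(\rho)$ be the mass of $\hat T$ in the ball of radius $\rho$ about $z$, both computed with the constant metric $g(z)$. Comparison with the cone over a slice gives $m\,\mathfrak m\le(1+C\rho)\rho\,\mathfrak m'$. Hence
$$\rho\mapsto e^{C\rho}\rho^{-m}\mathfrak m(\rho)\quad\text{is nondecreasing.}\tag{3.2}$$
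The usual consequences follow as in [Si, Chapter 7].

- The density $\Theta(z)=\lim\mathfrak m(\rho)/(\omega_m\rho^m)$ exists, is upper semicontinuous, and is at least $1$ on $\operatorname{spt}\hat T$.
- If $r_k\downarrow0$, a subsequence of $T_{r_k}$ converges, together with masses and supports, to a Euclidean area-minimizing cone $T_0$ with $\Theta(T_0,0)=\Theta(p)$.
- If moreover $z_k\to z$, then $\limsup\Theta(r_kz_k)\le\Theta(T_0,z)$.

The set
$$V(T_0)=\{z:\ x_m=0,\ \Theta(T_0,z)\ge\Theta(T_0,0)\}$$
is a linear subspace along which $T_0$ is invariant. We call $T_0$ *flat* if, after an admissible rotation, $T_0=Q[\![\pi_0]\!]$ with $Q=\Theta(p)$.

**Proposition 3.3.** *If $\dim V(T_0)\ge m-2$, then $T_0$ is flat.*

*Proof.* Split off an $(m-2)$-dimensional subspace of $V(T_0)$. What remains is a two-dimensional area-minimizing cone, hence a sum of multiples of planes which meet only at the origin [Mo]. Since $\iota_\sharp T_0=-T_0$, none of these planes lies in $\{x_m=0\}$. So each of them meets this hyperplane in a line. Its mirror image belongs to the cone and contains the same line, so the two planes coincide. Therefore every plane contains $e_m$, and there is only one. ∎

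## 4. Even Dir-minimizers

We use the space $\mathcal A_Q=\mathcal A_Q(\mathbb R^n)$ with its metric $\mathcal G$. For $u=\sum_l[\![u_l]\!]$ we write $\operatorname{Dir}(u,A)=\int_A|Du|^2$, and we call $Q^{-1}\sum_lu_l$ the average of $u$. We need the following facts from [DS1].

**(D1)** $\mathcal A_Q$ is bi-Lipschitz equivalent to a Lipschitz retract of a Euclidean space (Theorem 2.1). Hence Lipschitz extension, Lipschitz truncation, Poincaré inequalities and Rellich's theorem are available. Moreover, given maps $f,w$ on an annulus $A$ of width $\eta$, there is a map equal to $f$ on the outer sphere and to $w$ on the inner one, with energy at most
$$C\int_A\big(|Df|^2+|Dw|^2+\eta^{-2}\mathcal G(f,w)^2\big).\tag{4.1}$$

**(D2)** Dir-minimizers with given trace exist and are continuous in the interior. There is $\alpha\in(0,\frac12]$ such that a minimizer in $B_r$ with trace in $W^{1,2}(\partial B_r)$ satisfies
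$$(m-2+2\alpha)\operatorname{Dir}(u,B_r)\le r\operatorname{Dir}(u|_{\partial B_r})$$
(Theorems 0.8 and 3.9, Proposition 3.10).

**(D3)** Let $u\not\equiv Q[\![0]\!]$ be locally Dir-minimizing in a ball, with zero average. Then $\{u=Q[\![0]\!]\}$ has dimension at most $m-2$. At each point of this set, normalized rescalings of $u$ subconverge locally uniformly to a *tangent map*: a nontrivial minimizer with zero average, homogeneous of positive degree. If $u$ is homogeneous, a tangent map at $x_0\ne0$ is invariant along $x_0$ and restricts to a minimizer on $x_0^\perp$ (Theorem 3.19, Proposition 3.22, Lemma 3.24).

**(D4)** If $m=2$, then outside a discrete set a minimizer is locally a sum of harmonic sheets, any two of which are disjoint or equal (Theorem 0.12).

**Theorem 4.1.** *Let $u\not\equiv Q[\![0]\!]$ be locally Dir-minimizing in a ball centered at $0$, even in $x_m$, with zero average. Then*
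$$\mathcal Z(u)=\{x:\ x_m=0,\ u(x)=Q[\![0]\!]\}$$
*is empty if $m=2$ and has dimension at most $m-3$ if $m\ge3$.*

*Proof.* Let $m=2$ and suppose $\mathcal Z(u)\neq\emptyset$. A tangent map $w$ at a point of $\mathcal Z(u)$ is even and homogeneous of some degree $\kappa>0$. By homogeneity, the decomposition in (D4) holds away from the origin. Near the ray $\theta=0$ the distinct sheets are
$$r^\kappa(a_l\cos\kappa\theta+b_l\sin\kappa\theta),$$
with distinct $a_l$. Evenness forces $b_l=0$. By analytic continuation, $w=\sum_l[\![a_lr^\kappa\cos\kappa\theta]\!]$ for $0\le\theta\le\pi$, with multiplicities, and some $a_l\ne0$. The sheets are also even about $\theta=\pi$, so $\sin\kappa\pi=0$ and $\kappa\ge1$. Then $w=Q[\![0]\!]$ on the ray $\theta=\pi/(2\kappa)$, which contradicts (D3).

For $m\ge3$ we use Federer's reduction and induction on $m$. Suppose $\mathcal H^s(\mathcal Z(u))>0$ with $s>m-3$. Blow up at a point where $\mathcal Z(u)$ has positive upper $\mathcal H^s_\infty$-density, along radii realizing it. Since $\mathcal H^s_\infty$ is upper semicontinuous under convergence of compact sets, we get an even tangent map $w$ with $\mathcal H^s(\mathcal Z(w))>0$. Repeat this at a point of $\mathcal Z(w)\setminus\{0\}$. The new tangent map $w'$ is invariant along a line in $\{x_m=0\}$, and $\mathcal H^s(\mathcal Z(w'))>0$. But $\mathcal Z(w')=\mathbb R\times\mathcal Z(w'')$, where $w''$ satisfies the hypotheses in dimension $m-1$. This contradicts the inductive assumption. ∎

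## 5. Lipschitz approximation and harmonic limits

In this section points are denoted by $(x,v)$, and constants depend only on $m,n,Q$. We consider integral currents $S$ with no boundary in $B_1\times\mathbb R^n$ and $\mathbf p_\sharp S=Q[\![B_1]\!]$. The excess measure and its upper density are
$$\mathbf e_S(A)=\|S\|(A\times\mathbb R^n)-Q|A|=\frac12\int_{A\times\mathbb R^n}|\vec S-\vec\pi_0|^2\,d\|S\|,\qquad\mathbf d(x)=\limsup_{s\downarrow0}\frac{\mathbf e_S(B_s(x))}{|B_s|}.$$
The *height* of $S$ over a ball $B$ (by default $B_1$) is the supremum of $|v|$ on $\operatorname{spt}S\cap(B\times\mathbb R^n)$. We write $\Theta^*(S,z)$ for the upper density of $\|S\|$ and $\mathbf G_f$ for the graph current of a Lipschitz $Q$-valued map [DS2].

**Definition 5.1.** $S$ is *$\varepsilon$-minimal* if its height is at most $1$ and the following hold.

(a) Let $B\subset B_1$ be a ball over which $S$ has height at most $h\le1$. For every integral cycle $Z$ with compact support in $B\times\{|v|\le h\}$,
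$$\mathbf e_S(B)\le(1+\varepsilon)\,\mathbf e_{S+Z}(B)+\varepsilon h^2|B|.$$

(b) For all $z$ and $\rho$ we have $\|S\|(\mathbf B_\rho(z))\le(Q+2)\omega_m\rho^m$. If $z\in\operatorname{spt}S$ and $\mathbf B_\rho(z)\subset B_1\times\mathbb R^n$, then
$$\|S\|(\mathbf B_\rho(z))\ge(1-\varepsilon)\max\{1,\Theta^*(S,z)\}\,\omega_m\rho^m.$$

If $S$ has height at most $s$ over $B_s(x)\subset B_1$, then restricting to this ball and dilating about $(x,0)$ gives another $\varepsilon$-minimal current.

**Theorem 5.2.** *There are $\varepsilon_0,h_0,\sigma_0\in(0,1)$ and $C$ with the following properties. Let $S$ be $\varepsilon_0$-minimal, with height at most $h\le h_0$.*

*(i) $\mathbf e_S(B_{1-\delta})\le C\delta^{-2}h^2$ for $0<\delta<1$.*

*(ii) $\sup_{\operatorname{spt}S}(1-|x|)^m|v|^2\le C\int|v|^2\,d\|S\|$.*

*(iii) Let $|\log h|^{-3}\le\delta\le\frac14$. There are a map $f:B_{1-\delta}\to\mathcal A_Q$ with $|f_l|\le h$, and a Borel set $K$ over which $\mathbf G_f=S$, such that*
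$$\operatorname{Lip}f\le h^{\sigma_0},\qquad\operatorname{Dir}(f)\le C\delta^{-2}h^2,\qquad|B_{1-\delta}\setminus K|+\mathbf e_S(B_{1-\delta}\setminus K)\le h^{2+\sigma_0}.$$
*In particular $\|S-\mathbf G_f\|(B_{1-\delta}\times\mathbb R^n)\le Ch^{2+\sigma_0}$.*

**Theorem 5.3.** *Let $S_k$ be $\varepsilon_k$-minimal with height at most $h_k$, where $\varepsilon_k\to0$ and $0<h_k\to0$. Along a subsequence there is a locally Dir-minimizing $u:B_{1/4}\to\mathcal A_Q$ with the following properties.*

*(i) For each Lipschitz $\chi:\mathbb R^n\to\mathbb R$, the functions $x\mapsto\langle S_k,\mathbf p,x\rangle(\chi(v/h_k))$ converge to $\sum_l\chi(u_l)$ in $L^1(B_{1/4})$.*

*(ii) Let $z_k=(x_k,v_k)\in\operatorname{spt}S_k$, with $x_k\to x_0\in B_{1/4}$ and $v_k/h_k\to v_0$. Then $v_0$ occurs in $u(x_0)$ with multiplicity at least $\max\{1,\limsup\Theta^*(S_k,z_k)\}$.*

### 5.1. Proof of Theorem 5.2(i)

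Fix $\rho<\rho'<1$. Take $0\le\chi\le1$ with $\chi=0$ on $B_\rho$, $\chi=1$ outside a compact subset of $B_{\rho'}$, and $|D\chi|\le2/(\rho'-\rho)$. Let $S'$ be the image of $S$ under $\Psi(x,v)=(x,\chi(x)v)$. Over $B_\rho$ it equals $Q[\![B_\rho]\!]$.

Let $\vec\xi$ be a unit simple $m$-vector. The map $\Lambda^mD\Psi$ preserves its component along $\vec\pi_0$. The remaining part of the image has length at most $C(|\vec\xi-\vec\pi_0|+h|D\chi|)$. Distinguishing whether or not $\langle\vec\xi,\vec\pi_0\rangle\ge\frac12$, we find
$$|\Lambda^mD\Psi\,\vec\xi|-\langle\vec\xi,\vec\pi_0\rangle\le C\big(|\vec\xi-\vec\pi_0|^2+h^2|D\chi|^2\big).$$
The mass of $S$ is bounded by (b), so (a) with $Z=S'-S$ gives
$$\mathbf e_S(B_\rho)\le C\,\mathbf e_S(B_{\rho'}\setminus B_\rho)+Ch^2(\rho'-\rho)^{-2}.$$
Add $C\,\mathbf e_S(B_\rho)$ to both sides and apply the standard iteration lemma [Gi, Chapter V, Lemma 3.1]. ∎

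### 5.2. A comparison lemma

We first recall an approximation that does not use minimality [DS3, Propositions 3.2 and 3.3]. For Lipschitz $\chi$, the function $\Phi_\chi(x)=\langle S,\mathbf p,x\rangle(\chi(v))$ is in $BV$, and
$$|D\Phi_\chi|(A)^2\le C\operatorname{Lip}(\chi)^2\,\mathbf e_S(A)\,\|S\|(A\times\mathbb R^n).\tag{5.1}$$
For a ball $U\subset B_1$ and $\lambda$ at most a small constant $\lambda_0$, put
$$K_\lambda=\{x\in U:\ \mathbf e_S(U\cap B_s(x))\le\lambda|B_s|\ \text{ for all }s>0\}.$$
Almost every slice over $K_\lambda$ is a sum of $Q$ Dirac masses. By (5.1) and the Poincaré inequality, these slices form a $C\sqrt\lambda$-Lipschitz map. Extend it to $U$ and project its values onto $\{|v|\le h\}$. The resulting *$\lambda$-approximation* $f$ satisfies
$$\operatorname{Lip}f\le C\sqrt\lambda,\qquad\mathbf G_f=S\ \text{ over }K_\lambda,\qquad|U\setminus K_\lambda|\le C\lambda^{-1}\mathbf e_S(U).$$
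The excess of a Lipschitz graph has density $\frac12|Df|^2+O(|Df|^4)$. Hence also $\operatorname{Dir}(f,U)\le C\mathbf e_S(U)$.

**Lemma 5.4.** *For each $\theta>0$ there is $\varepsilon>0$ with the following property. Let $S$ be $\varepsilon$-minimal with height at most $h$, let $U=B_{4s}(x_0)\subset B_1$, and suppose*
$$h^2\le t\le\varepsilon,\qquad\mathbf e_S(U)\le ts^m.$$
*Then there is a Lipschitz $f:U\to\mathcal A_Q$ with $|f_l|\le h$ such that*
$$\int_U\big(\tfrac12|Df|^2-\mathbf d\big)_+\le\theta ts^m,\qquad\|S-\mathbf G_f\|(U\times\mathbb R^n)\le t^{1/2}s^m.\tag{5.2}$$
*Moreover, for $\rho\le2s$ and every $w\in W^{1,2}(B_\rho(x_0),\mathcal A_Q)$ with the same trace as $f$,*
$$\mathbf e_S(B_\rho(x_0))\le\tfrac12\operatorname{Dir}(w,B_\rho(x_0))+\theta ts^m.\tag{5.3}$$

*Proof.* Translate and dilate so that $U=B_4$. The height bound becomes $h/s$, while the additive error in (a) stays below $\varepsilon t|B|$. All maps below take values in $\{|v|\le h/s\}$, as we may arrange by projecting. The symbol $o(\cdot)$ refers to $\varepsilon\to0$.

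*Truncation.* Let $w\in W^{1,2}(B_4,\mathcal A_Q)$ have energy at most $Ct$, and let $M$ be the maximal function of $|Dw|$. Summing over dyadic levels $\ell$,
$$\sum_\ell\ell^2|\{M>\ell\}|\le C\int M^2\le Ct.$$
So some $\ell\in[t^{1/(4m)},t^{1/(8m)}]$ satisfies $\ell^2|\{M>\ell\}|\le Ct/|\log t|$. Lipschitz truncation at this level gives $\tilde w$ with
$$\operatorname{Lip}\tilde w=o(1),\qquad|\{w\ne\tilde w\}|\le Ct^{1-\frac1{2m}},\qquad\operatorname{Dir}(\tilde w,\{w\ne\tilde w\})=o(t).$$

*The map $f$.* Let $f_0$ be the $\lambda_0$-approximation, $f=\tilde f_0$, and $K=K_{\lambda_0}\cap\{f=f_0\}$. Then $\operatorname{Dir}(f,B_4\setminus K)=o(t)$, and $\frac12|Df|^2=(1+o(1))\mathbf d$ almost everywhere on $K$. The mass of $S-\mathbf G_f$ over $B_4$ is at most $Ct^{1-1/(2m)}$. This proves (5.2).

*The competitor.* In (5.3) we may assume $\operatorname{Dir}(w,B_\rho)\le2t$. Extend $w$ by $f$ and truncate it. Over $B_3\setminus B_2$ the mass of $S-\mathbf G_{\tilde w}$ is at most $Ct^{1-1/(2m)}$. So for some $\rho'\in(2,3)$ its slice at $|x|=\rho'$ obeys the same bound. By the isoperimetric inequality this slice has a filling of mass at most
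$$Ct^{(1-\frac1{2m})\frac m{m-1}}=o(t).$$
Project the filling into the convex set $\overline B_{\rho'}\times\{|v|\le h/s\}$. Replace $S$ over $B_{\rho'}$ by $\mathbf G_{\tilde w}$ plus the filling, and apply (a) in $B_3$:
$$\mathbf e_S(B_{\rho'})\le\tfrac12\operatorname{Dir}(w,B_\rho)+\tfrac12\operatorname{Dir}(f,B_{\rho'}\setminus B_\rho)+o(t).$$
The middle term is at most $\mathbf e_S(B_{\rho'}\setminus B_\rho)+o(t)$. This gives (5.3). ∎

**Corollary 5.5.** *Let $\alpha$ be as in (D2). If $\varepsilon_0$ and $h_0$ are small, every $S$ as in Theorem 5.2 satisfies*
$$\mathbf e_S(B_s(x))\le Ch^2s^{m-2+\alpha}\qquad\text{for }x\in B_{1/4},\quad h^{1+\alpha/4}\le s\le\tfrac14.\tag{5.4}$$

*Proof.* In Lemma 5.4, normalize $s=1$ and put $\phi(\rho)=\frac12\operatorname{Dir}(f,B_\rho)$. Take for $w$ a minimizer. By (5.2), (5.3) and (D2),
$$\phi(\rho)\le\frac{\rho\,\phi'(\rho)}{m-2+2\alpha}+2\theta t\qquad\text{for a.e. }\rho<2.$$
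Thus $(\phi-2\theta t)\rho^{2-m-2\alpha}$ is nondecreasing. Using (5.3) with $w=f$ we get
$$\mathbf e_S(B_\rho)\le(C\rho^{m-2+2\alpha}+3\theta)t.$$
Write $E(s)=s^{-m}\mathbf e_S(B_s(x))$. Choosing first $\kappa$ and then $\theta$ small, we obtain
$$E(\kappa s)\le\kappa^{\alpha-2}\max\{E(s),h^2\}$$
whenever the maximum is below a fixed constant. Iterate, starting from $E(\frac14)\le Ch^2$. The smallness persists because $h^2s^{\alpha-2}\le h^{\alpha/2}$ for $s\ge h^{1+\alpha/4}$. ∎

### 5.3. Proof of Theorem 5.3

Apply Lemma 5.4 on $B_{1/2}$ with $t=Ch_k^2$ and $\theta_k\to0$. The maps $u_k=f_k/h_k$ are bounded in $W^{1,2}\cap L^\infty$, so a subsequence converges in $L^2$ to some $u$. Statement (i) follows from (5.2).

By (5.2) and (5.3), $u_k$ minimizes the energy in each $B_\rho$, $\rho\le\frac14$, up to an error $o(1)$. Let $w$ agree with $u$ outside $B_{\rho_0}$, where $\rho_0<\frac14$. For small $\eta$, choose an annulus $B_\rho\setminus B_{\rho-\eta}\subset B_{1/4}\setminus B_{\rho_0}$ on which $u$ and infinitely many $u_k$ have energy at most $C(\rho_0)\eta$. Gluing $w$ to $u_k$ by (4.1) gives
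$$\operatorname{Dir}(u,B_\rho)\le\operatorname{Dir}(w,B_\rho)+C(\rho_0)\eta.$$
Hence $u$ is locally minimizing.

For (ii), fix $\eta>0$ and set
$$\chi(v)=(1-|v-v_0|/\eta)_+,\qquad\Phi_k(x)=\langle S_k,\mathbf p,x\rangle(\chi(v/h_k)),\qquad s_k=h_k^{1+\alpha/4}.$$
Since $s_k=o(h_k)$, we have $\chi(v/h_k)=1-o(1)$ on $\mathbf B_{s_k}(z_k)$. Therefore, by (b) and (5.4),
$$\int_{B_{s_k}(x_k)}\Phi_k\ \ge\ (1-o(1))\|S_k\|(\mathbf B_{s_k}(z_k))-\mathbf e_{S_k}(B_{s_k}(x_k))\ \ge\ \big(\max\{1,\Theta^*(S_k,z_k)\}-o(1)\big)|B_{s_k}|.$$
By (5.1) and (5.4), $|D\Phi_k|(B_s(x_k))\le C\eta^{-1}s^{m-1+\alpha/2}$ for $s_k\le s\le\frac14$. Summing the Poincaré inequality over dyadic radii, the means of $\Phi_k$ on $B_s(x_k)$ and on $B_{s_k}(x_k)$ differ by at most $C\eta^{-1}s^{\alpha/2}$. Now let $k\to\infty$, then $s\to0$ using the continuity of $u$, and finally $\eta\to0$. ∎

### 5.4. Proof of Theorem 5.2(ii)

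Choose $(x_0,v_0)\in\operatorname{spt}S$ where $(1-|x|)^{m/2}|v|$ is at least half its supremum, and set $s=(1-|x_0|)/2$. The height over $B_s(x_0)$ is at most $2^{1+m/2}|v_0|$. It suffices to prove
$$\int_{B_s(x_0)\times\mathbb R^n}|v|^2\,d\|S\|\ge c\,s^m|v_0|^2.$$
By (b), applied with radius $\min\{s,|v_0|/2\}$, this holds with $c$ depending only on a positive lower bound for $|v_0|/s$.

So, if no choice of $\varepsilon_0$ and $c$ worked, dilation would produce a sequence as in Theorem 5.3 with $\int|v|^2d\|S_k\|=o(h_k^2)$ and with points $(0,v_k)\in\operatorname{spt}S_k$, $|v_k|=2^{-1-m/2}h_k$. Part (i) of that theorem would give $u\equiv Q[\![0]\!]$, contradicting part (ii). ∎

### 5.5. Proof of Theorem 5.2(iii)

*Step 1: a reverse Hölder inequality.* We claim that there is a small constant $\lambda_1$ with the following property. If $h\le\lambda\le\lambda_1$, $B_{4s}(x)\subset B_1$, and
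$$\mathbf e_S(B_s(x))\ge\lambda|B_s|,\qquad\mathbf e_S(B_{4s}(x))\le\lambda|B_{4s}|,$$
then
$$\sqrt\lambda\,s^m\le C\int_{B_{2s}(x)\cap\{\mathbf d>c\lambda\}}\sqrt{\mathbf d}.\tag{5.5}$$

Normalize $s=1$ and take $f$ from Lemma 5.4 with $t=\lambda|B_4|$. Given $\eta>0$, choose an annulus of width $\eta$ in $B_2\setminus B_1$ on which $f$ has energy at most $C\eta\lambda$. By (D1), the Poincaré inequality in $L^1$ and interpolation, there is a constant $f_*\in\mathcal A_Q$ with
$$\int_{B_2}\mathcal G(f,f_*)^2\le\eta^3\operatorname{Dir}(f,B_2)+C_\eta\Big(\int_{B_2}|Df|\Big)^2.$$
Glue $f_*$ to $f$ across the annulus. Then (4.1), (5.3) and (5.2) give
$$\lambda\le C\eta\lambda+C_\eta\theta\lambda+C_\eta\Big(\int_{B_2}\sqrt{\mathbf d}\Big)^2.$$
Choose $\eta$, and then $\theta$, to absorb the first two terms. For small $c$ the contribution of $\{\mathbf d\le c\lambda\}$ can be absorbed as well. This proves (5.5).

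*Step 2: covering.* Let $U=B_{1-\delta/2}$ and $s_0=h^{1/(2m)}$. By (i), $\mathbf e_S(U)\le Ch^2|\log h|^6$. For $h\le\lambda\le\lambda_1$ and $x\in U\setminus K_\lambda$, let $s(x)$ be the supremum of the radii with $\mathbf e_S(U\cap B_s(x))>\lambda|B_s|$. Then $10s(x)\le s_0$ if $h$ is small.

If $\rho\le1-\delta/2$ and $x\in B_{\rho-s_0}$, Step 1 applies with radius $s(x)$. Vitali's lemma for the balls $B_{2s(x)}(x)$ yields
$$\lambda|B_{\rho-s_0}\setminus K_\lambda|+\mathbf e_S(B_{\rho-s_0}\setminus K_\lambda)\le C\sqrt\lambda\int_{B_\rho\cap\{\mathbf d>c\lambda\}}\sqrt{\mathbf d}.\tag{5.6}$$

*Step 3: iteration.* Put $\mathcal U(\lambda,\rho)=\mathbf e_S(B_\rho\cap\{\mathbf d>\lambda\})$. This includes the singular part of $\mathbf e_S$. For $\Gamma\ge1$, the left side of (5.6) is at least $\mathcal U(\Gamma\lambda,\rho-s_0)$. The right side is at most
$$C_1\big(\mathcal U(c\lambda,\rho)-\mathcal U(\Gamma\lambda,\rho)\big)+C_1\Gamma^{-1/2}\,\mathcal U(\Gamma\lambda,\rho),$$
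with $C_1\ge1$ independent of $\Gamma$. Taking $\Gamma=4C_1^2$ gives
$$\mathcal U(\Gamma\lambda,\rho-s_0)\le\frac{C_1}{C_1+1/2}\,\mathcal U(c\lambda,\rho).$$
Going from level $h$ to level $\sqrt h$ takes a number of steps comparable to $|\log h|$. The total loss of radius is at most $Cs_0|\log h|<\delta/4$. Hence, for some constant $\sigma'\in(0,\frac12]$,
$$\mathcal U(\sqrt h,1-\tfrac34\delta)\le h^{2+\sigma'}.$$
Finally let $\lambda=h^{\sigma'/2}$, let $f$ be the $\lambda$-approximation on $U$, and let $K=K_\lambda$. For $\rho=1-\frac34\delta$ the right side of (5.6) is at most $Ch^{2+\sigma'}$. The conclusions follow with $\sigma_0=\sigma'/8$. ∎

## 6. Minimal center manifolds

We return to $\hat T$. Constants may now depend on $\Sigma$, $T$ and $p$.

**Definition 6.1.** A *minimal graph* on $B_r$ is a map $\varphi\in C^{3,1/2}(\overline{B_r^+},\mathbb R^n)$ which solves the minimal surface system of $g$ and has $\partial_m\varphi=0$ on $\{x_m=0\}$. We extend it evenly to $B_r$ and write $\varphi_r(x)=\varphi(rx)/r$. Its Hölder norms are always taken on the half ball.

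The Neumann condition says that the graph is orthogonal to $\partial\Sigma$. By Schauder theory $\varphi$ is smooth up to the flat part of the boundary. A $C^2$ bound for $\varphi_r$ bounds all its derivatives on smaller half balls.

**Assumption 6.2.** $Q=\Theta(p)$ is an integer and $r\le\varepsilon$. In $\mathbf C_r=B_r\times\{|y|<2r\}$ the support of $\hat T$ lies in $\{|y|\le\varepsilon r\}$, and $\mathbf p_\sharp(\hat T\llcorner\mathbf C_r)=Q[\![B_r]\!]$. Finally, $\varphi$ is a minimal graph on $B_r$ with $\|\varphi_r\|_{C^{3,1/2}}\le\varepsilon$.

In this situation we let $S$ be the image of $T_r\llcorner\mathbf C_1$ under $(x,y)\mapsto(x,y-\varphi_r(x))$. We denote the average of the sheets by
$$\bar y(x)=Q^{-1}\langle\hat T\llcorner\mathbf C_r,\mathbf p,x\rangle(y).$$

**Theorem 6.3.** *Under Assumption 6.2 with $\varepsilon$ small, $S$ is $C\varepsilon$-minimal.*

**Theorem 6.4.** *Under Assumption 6.2, let $S$ have height at most $h$, with $\varepsilon$ and $h$ small, and let $|\log h|^{-3}\le\delta\le\frac14$. Then there is a minimal graph $\varphi'$ on $B_{(1-2\delta)r}$ such that*
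$$\|\varphi'_r-\varphi_r\|_{C^{3,1/2}}\le C\delta^{-C}h,\qquad r^{-m-1}\int_{B_{(1-2\delta)r}}|\bar y-\varphi'|\le C\delta^{-C}h^2.$$

### 6.1. Expansion of the area

Let $\varphi$ be a minimal graph. On $\{x_m\ge0\}$ use the coordinates $(x,v)$, $v=y-\varphi(x)$. Let $F(x,v,P)$ be the $g$-area integrand for graphs in these coordinates, where $P=(P_1,\dots,P_m)$ and $P_i\in\mathbb R^n$. The constants in this subsection depend only on bounds for $g$ and $\|\varphi\|_{C^3}$, so its statements can be used before or after dilation.

**Lemma 6.5.** *There is a $C^2$ $(m-1)$-form $\beta$, with vanishing pull-back to $\{x_m=0\}$, such that the parametric integrand $\mathbf R(z,\vec\xi)=|\vec\xi|_g-\langle d\beta,\vec\xi\rangle$ has the nonparametric form*
$$R(x,v,P)=\frac12\sum_{i,j}a^{ij}(x)\,b_x(P_i,P_j)+R'(x,v,P).$$
*The symmetric matrix $a$ and the scalar product $b$ are smooth functions of $g(x,\varphi(x))$ and $D\varphi(x)$. They are Euclidean when $g$ is Euclidean and $D\varphi=0$. Moreover*
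$$a^{mj}=0\quad\text{on }\{x_m=0\}\text{ for }j<m,\tag{6.1}$$
*and, for bounded $v$ and $P$,*
$$|R'|+|R'_x|\le C(|v|^2+|v||P|+|P|^3),\quad|R'_v|\le C(|v|+|P|),\quad|R'_P|\le C(|v|+|P|^2).\tag{6.2}$$

*Proof.* Let $E_i=(e_i,\partial_i\varphi)$, $\gamma_{ij}=g(E_i,E_j)$ and $J=\sqrt{\det\gamma}$. Decompose a vertical vector as $w=\sum_it^i(w)E_i+w^\perp$, with $w^\perp$ normal to the graph. Put
$$a^{ij}=J\gamma^{ij},\qquad b(w,w')=g(w^\perp,w'^\perp),\qquad c^{ij}(w,w')=J\big(t^i(w)t^j(w')-t^j(w)t^i(w')\big).$$
Expanding the Gram determinant gives
$$F(x,0,P)=J+\sum_iJt^i(P_i)+\frac12\sum_{i,j}\big(a^{ij}b(P_i,P_j)+c^{ij}(P_i,P_j)\big)+O(|P|^3).$$
The minimal surface system for $\varphi$ says that $F_v(x,0,0)=\sum_i\partial_i(Jt^i)$.

Let $dx^{(i)}=e_i\lrcorner\,dx$ and $dx^{(ij)}=e_j\lrcorner\,dx^{(i)}$, where $dx=dx_1\wedge\dots\wedge dx_m$. Define
$$\beta=\Big(\int_0^{x_m}J\Big)dx^{(m)}+\sum_iJt^i(v)\,dx^{(i)}+\frac14\sum_{i,j}c^{ij}(v,dv)\wedge dx^{(ij)}.$$
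On a graph, $d\beta$ has density
$$J+\sum_i\big(\partial_i(Jt^i)(v)+Jt^i(P_i)\big)+\frac12\sum_{i,j}\big((\partial_ic^{ij})(v,P_j)+c^{ij}(P_i,P_j)\big).$$
Subtracting this from $F$ removes the constant term, the linear terms and the terms $c^{ij}(P_i,P_j)$. Taylor's formula gives (6.2).

On $\{x_m=0\}$ the vector $E_m=e_m$ is orthogonal to the other $E_j$ and to all vertical vectors. This gives (6.1), and also $t^m=0$ and $c^{mj}=0$ there. So the pull-back of $\beta$ vanishes. ∎

Let $S$ denote the current $\hat T$ in the coordinates $(x,v)$, and let $B$ be a ball centered at $0$. Consider a $C^1$ vector field $X=(Y(x),V(x,v))$ on $\{x_m\ge0\}$ which vanishes for $x$ outside a compact subset of $B$ and has $Y^m=0$ on $\{x_m=0\}$. Its flow, extended by reflection, produces competitors for $\hat T$. Hence $S\llcorner\{x_m>0\}$ is stationary along $X$ for the $g$-area and, by Lemma 3.1, for $\mathbf R$.

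Both integrands are $C^1$. Therefore, for $I\in\{F,R\}$ and any $f:B\to\mathcal A_Q$ with $|f_l|\le1$ and $\operatorname{Lip}f\le1$,
$$\begin{aligned}\Big|\int_{B^+}\sum_l\Big[&I\operatorname{div}Y+I_x\cdot Y-\sum_{i,j}(I_{P_i}\cdot\partial_jf_l)\,\partial_iY^j\\&+I_v\cdot V+\sum_iI_{P_i}\cdot\partial_i\big(V(x,f_l)\big)\Big]\Big|\le C\|X\|_{C^1}\|S-\mathbf G_f\|(B\times\mathbb R^n).\end{aligned}\tag{6.3}$$
Here $I$ is evaluated at $(x,f_l,Df_l)$, and the integral is the first variation of $\mathbf G_f\llcorner\{x_m>0\}$.

### 6.2. Proof of Theorem 6.3

After dilation, $g$ is $C\varepsilon$-close to the Euclidean metric in any fixed $C^k$ norm on the half-space. For the Euclidean metric and $\varphi=0$ we have $\mathbf R=\frac12|\vec\xi-\vec\pi_0|^2$ on unit simple $m$-vectors. The difference of the two integrands is $O(\varepsilon)$ in $C^2$ as a function of $(v,\vec\xi)$, and it vanishes with its first derivatives at $(0,\vec\pi_0)$. Hence
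$$\big|\mathbf R-\tfrac12|\vec\xi-\vec\pi_0|^2\big|\le C\varepsilon\big(|\vec\xi-\vec\pi_0|^2+|v|^2\big)\qquad\text{for }|v|\le1.$$

Let $B,h,Z$ be as in Definition 5.1(a). By (3.1) and Lemma 3.1, passing from $S$ to $S+Z$ does not decrease the integral of $\mathbf R$ over $\{x_m>0\}$. The same holds over $\{x_m<0\}$ for the reflected integrand. Since $S$ has no mass on $\{x_m=0\}$, adding the two inequalities gives
$$(1-C\varepsilon)\,\mathbf e_S(B)\le(1+C\varepsilon)\,\mathbf e_{S+Z}(B)+C\varepsilon h^2|B|.$$
This is (a).

By (3.2) and $\Theta(p)=Q$, all mass ratios of $\hat T$ in small balls near $p$ are at most $Q+1$. In balls of radius at most $r$ they are at least $1-Cr$ times the density at the center. The change of metric and of coordinates alters masses, radii and densities by factors $1+O(\varepsilon)$. This gives (b). ∎

### 6.3. Proof of Theorem 6.4

We work after dilation by $1/r$. For $\rho\in[\frac12,1]$, let $\mathcal X$ be the space of $C^{3,1/2}$ maps on $\overline{B_\rho^+}$ satisfying the Neumann condition. Let $\mathcal M:\mathcal X\to C^{1,1/2}$ be the minimal surface operator.

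**Lemma 6.6.** *If $r$ and $\|\psi\|_{\mathcal X}$ are small, there is $\psi'\in\mathcal X$ with $\mathcal M(\psi')=0$ and $\|\psi'-\psi\|_{\mathcal X}\le C\|\mathcal M(\psi)\|_{C^{1,1/2}}$.*

*Proof.* The Laplacian $\mathcal X\to C^{1,1/2}$ has a bounded right inverse $\mathcal N$: extend the datum to the half-space with compact support and take its Neumann potential. Near $\psi$, the differential of $\mathcal M$ is close to the Laplacian. So $q\mapsto q-\mathcal M(\psi+\mathcal Nq)$ is a contraction of the ball of radius $2\|\mathcal M(\psi)\|$. Its fixed point gives $\psi'=\psi+\mathcal Nq$. ∎

Let $f$ be given by Theorem 5.2(iii) on $B=B_{1-\delta}$. Let $\bar f$ be its average on $B^+$, extended evenly. Then $\|\bar f\|_{W^{1,2}}\le Ch/\delta$. Since $\mathbf G_f=S$ over $K$,
$$\int_B|\bar y_r-\varphi_r-\bar f|\le Ch^3,\qquad\text{where }\bar y_r(x)=\bar y(rx)/r.\tag{6.4}$$

Let $\mathcal B$ be the second variation of $\int_{B^+}F$ at $v=0$, and $\mathcal J$ the associated Jacobi operator. Use (6.3) with $I=F$, $Y=0$ and $V=\zeta(x)$, and expand around $(v,P)=0$. The term of order zero vanishes because $\varphi$ is a minimal graph. Thus
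$$|\mathcal B(\bar f,\zeta)|\le C\delta^{-2}h^2\|\zeta\|_{C^1}.\tag{6.5}$$
By approximation this holds for every $\zeta\in C^1(\overline B)$ which vanishes on $\partial B$.

In Fermi coordinates, $F$ is even in $P_m$ on $\{x_m=0\}$. So $F_{P_mv}$ and $F_{P_mP_j}$, $j<m$, vanish there when $P=0$. Consequently the reflection of $\mathcal J$ has Lipschitz coefficients on $B$, which are $C\varepsilon$-close in Lipschitz norm to those of the Laplacian. Its Dirichlet problem is therefore uniquely solvable in $W^{1,2}$ and in $W^{2,2m}\subset C^1(\overline B)$.

Let $w$ solve $\mathcal Jw=0$ with $w-\bar f\in W^{1,2}_0(B)$. It is even, and on $B^+$ it solves the conormal problem, whose boundary condition reduces to $\partial_mw=0$. Schauder estimates give
$$\|w\|_{C^{3,1/2}(B^+_{1-2\delta})}\le C\delta^{-C}h.$$
Next solve $\mathcal J\zeta=(\bar f-w)/|\bar f-w|$ with zero boundary values, the right side being $0$ where $\bar f=w$. Then $\zeta$ is even and $\|\zeta\|_{C^1}\le C$. So (6.5) gives
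$$\int_B|\bar f-w|\le C\delta^{-2}h^2.$$
Finally, $\|\mathcal M(\varphi_r+w)\|_{C^{1,1/2}}\le C\|w\|^2_{C^{3,1/2}}$ on $B^+_{1-2\delta}$. Lemma 6.6 gives a minimal graph $\varphi'_r$ within $C\delta^{-C}h^2$ of $\varphi_r+w$. Together with (6.4), this proves the theorem. ∎

## 7. Finite order of contact

For small $r$, consider all admissible rotations of the coordinates and all minimal graphs $\varphi$ on $B_r$ with $|D\varphi|+r|D^2\varphi|\le\frac1{10}$. Let $\mathbf h(r)$ be the smaller of $r$ and the infimum of
$$\sup\{|y-\varphi(x)|:\ (x,y)\in\operatorname{spt}\hat T\cap\mathbf B_r\}.$$
The function $\mathbf h$ is nondecreasing. If $\mathbf h(r)=0$ for some $r$, then by compactness $\operatorname{spt}\hat T$ lies in a minimal graph near $0$, and $p$ is regular by the constancy theorem. So $\mathbf h>0$ at a singular point.

**Theorem 7.1.** *If $p\in\operatorname{Sing}_b(T)$, there is $N$ such that $\mathbf h(2^{-J})\ge2^{-NJ}$ for infinitely many integers $J>0$.*

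### 7.1. Preliminary reductions

**Lemma 7.2.** *Let $p$ be singular and $r_k\downarrow0$. Suppose that $T_{r_k}\to Q[\![\pi_0]\!]$ after admissible rotations, which may depend on $k$. Then $\mathbf h(r_k)=o(r_k)$. Moreover, there are minimal graphs $\varphi_k$ satisfying Assumption 6.2 at radius $r_k/2$ with $\varepsilon_k\to0$, whose dilations tend to $0$ in every $C^j$, and such that*
$$|y-\varphi_k(x)|\le4\mathbf h(r_k)\qquad\text{on }\operatorname{spt}\hat T\cap\mathbf C_{r_k/2}.$$

*Proof.* Lemma 6.6 with $\psi=0$ and the convergence of the supports give $\mathbf h(r_k)=o(r_k)$. Choose graphs which attain the infimum up to a factor $2$. After dilation they subconverge smoothly, on compact subsets of each closed half of their domain, to a graph of slope at most $\frac1{10}$ containing $\pi_0\cap\mathbf B_1$. In $\mathbf B_{9/10}$ this limit equals $\pi_0$. So they can be rewritten as graphs over $B_{3/4}\subset\pi_0$ which tend smoothly to $0$. The Neumann condition is preserved, since admissible rotations fix $e_m$. The remaining claims follow from the convergence of the currents and their supports. ∎

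For the rest of this section we assume that Theorem 7.1 fails. Thus $p$ is singular and $\mathbf h(r)=O(r^\infty)$, meaning $O(r^N)$ for every $N$.

Each tangent cone is then supported in a $C^1$ graph, and so it is flat. Let $r_j=2^{-j}$. After rotations, Lemma 7.2 provides surfaces $M_j$ which are $O(r_j^\infty)$-close to $\operatorname{spt}\hat T$. The closeness holds in both directions, because $\mathbf p$ maps the support onto the base. Thus $M_j$ and $M_{j+1}$ are $O(r_j^\infty)$-close in $\mathbf B_{r_j/8}$. Their curvatures are at most $C/r_j$, so their tangent planes over the origin differ by $O(r_j^\infty)$. These planes converge, and the tangent cone is unique. We fix coordinates in which it is $Q[\![\pi_0]\!]$.

Apply Lemma 7.2 again in these coordinates. On $B_{r_j/4}$ we have $|\varphi_j-\varphi_{j+1}|=O(r_j^\infty)$. Interpolation with the bounds $|D^i\varphi_j|\le C_ir_j^{1-i}$ gives the same estimate in $C^4$. Summing over $j$, we get
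$$\sup_j\|\varphi_j\|_{C^4}<\infty,\qquad|\varphi_j(0)|+|D\varphi_j(0)|=O(r_j^\infty).$$
In particular, after restricting $\hat T$ to a small $\mathbf C_{r_0}$,
$$|y|\le C|x|^2\qquad\text{on }\operatorname{spt}\hat T.\tag{7.1}$$

Fix a large $\Lambda$ and define
$$\mathbf h_*(r)=\inf_\varphi\ \sup\{|y-\varphi(x)|:\ (x,y)\in\operatorname{spt}\hat T,\ |x|<r\},$$
where $\varphi$ ranges over the minimal graphs on $B_r$ with $\|\varphi\|_{C^{3,1/2}}\le\Lambda-r$. This norm is not rescaled. The function $\mathbf h_*$ is nondecreasing and $O(r^\infty)$. It is positive because $p$ is singular.

### 7.2. A three spheres inequality

Set $\sigma=\sigma_0/8$ and $\psi(t)=t+\log|t|$ for $t<-2$. Dots denote derivatives in $t$. Thus $\frac12\le\dot\psi\le1$ and $\ddot\psi=-t^{-2}$.

**Proposition 7.3.** *There are $r_0,N,C>0$ with the following property. Let $r_1<r_2<r_3<r_0$, $t_i=\log r_i$, $h=e^{-L}\le r_1^N$ and $1\le\tau\le L^2$. Suppose*
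$$\tau\big(\psi(t_3)-\psi(t_2)\big)=\tau\big(\psi(t_2)-\psi(t_1)\big)=\sigma L.$$
*If $\mathbf h_*(r_3)\le h$ and $\mathbf h_*(r_1)\le h^{1+2\sigma}$, then $\mathbf h_*(r_2)\le L^Ch^{1+\sigma}$.*

*Proof.* We use undilated coordinates. We write $h^{\kappa-}$ for a quantity bounded by $h^{\kappa-\eta}$, where $\eta$ is as small as we wish if $N$ is large. For example, $L^Cr_1^{-C}=h^{0-}$. Put $\delta=L^{-2}$. Both gaps $t_{i+1}-t_i$ are at least $\sigma/L$, which is much larger than $\delta$.

*Step 1: centering.* Choose $\varphi$ as in the definition of $\mathbf h_*(r_3)$, with height at most $2h$. By (7.1), $|\varphi|\le C|x|^2+2h$, so $|\varphi(0)|+|D\varphi(0)|\le C\sqrt h$. Hence Assumption 6.2 holds at radius $r_3$ with $\varepsilon=Cr_3$. Theorem 6.4 gives $\varphi'$ on $B_{(1-2\delta)r_3}$ with
$$\sup|\varphi'-\varphi|\le L^Ch,\qquad\|\varphi'-\varphi\|_{C^{3,1/2}}\le h^{1-},\qquad\int|\bar y-\varphi'|\le h^{2-}.$$
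Since $r_3-r_2\ge\sigma r_1/L$, we have $\|\varphi'\|_{C^{3,1/2}}\le\Lambda-r_2$. So $\varphi'$ is allowed in the definition of $\mathbf h_*(r_2)$.

From now on $v=y-\varphi'(x)$, and $S$ is the current in the coordinates $(x,v)$. Theorems 6.3 and 5.2(iii) give $f$ and $K$ on $B=B_{(1-3\delta)r_3}$ with
$$\begin{gathered}|f|\le L^Ch,\qquad\operatorname{Dir}(f)\le L^Ch^2r_3^{m-2},\qquad\operatorname{Lip}f\le h^{\sigma_0-},\\|B\setminus K|+\|S-\mathbf G_f\|(B\times\mathbb R^n)\le h^{2+\sigma_0-}.\end{gathered}\tag{7.2}$$
Almost everywhere on $K\cap B_{r_1}$, the values of $f$ differ from each other by at most $2\mathbf h_*(r_1)$, and their average is $\bar y-\varphi'$. Hence
$$\int_{B_{r_1}}|f|^2\le Ch^{2+4\sigma}r_1^m+h^{3-}\le Ch^{2+4\sigma}r_1^m.\tag{7.3}$$

*Step 2: variational identities.* Write $r=|x|$, $t=\log r$ and $k=m-2$. We work in $B^+\setminus B_{r_1/2}$, with the measure $d\nu=r^{-m}dx$. Let $a,b$ be given by Lemma 6.5 for $\varphi'$. In this region $|\varphi'|+|D\varphi'|\le Cr$, so $a$ and $b$ are within $Cr$ of being Euclidean. Their derivatives are bounded. Define
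$$\mu=\frac{\langle ax,x\rangle}{r^2},\qquad\Xi=\frac{ax}\mu.$$
Thus $\Xi$ is the field $d\nabla d/|\nabla d|^2$ for $d=|x|$ and the metric $a^{-1}$. It satisfies $\Xi\cdot x=r^2$ and $D\Xi=\mathrm{Id}+O(r)$. By (6.1) it is tangent to $\{x_m=0\}$. Set
$$H=\sum_lb(f_l,f_l),\qquad D=r^2\sum_{l,i,j}a^{ij}\,b(\partial_if_l,\partial_jf_l),$$
$$E=\sum_lb(f_l,\partial_\Xi f_l),\qquad G=\sum_lb(\partial_\Xi f_l,\partial_\Xi f_l).$$
Then $E^2\le HG$ and $G\le CD$.

Let $w=w(t)$ be smooth and compactly supported in this range of radii, and put $\mathrm{Err}(w)=\|w\|_{C^1}h^{2+\sigma_0-}$. Use (6.3) with $I=R$, first for the inner variation $Y=wr^{-k}\Xi$ and then for the outer variation $V=wr^{-k}v$. By (6.2) and (7.2),
$$\Big|\int\big[\tfrac12\dot wD+(kw-\dot w)\mu G\big]d\nu\Big|\le C\int r\big[|w|D+(|w|+|\dot w|)(H+\sqrt{HD})\big]d\nu+\mathrm{Err}(w),\tag{7.4}$$
$$\Big|\int\big[wD-(kw-\dot w)\mu E\big]d\nu\Big|\le C\int r\big[|w|\sqrt{HD}+(|w|+|\dot w|)H\big]d\nu+\mathrm{Err}(w).\tag{7.5}$$
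The term $\mathrm{Err}(w)$ contains the right side of (6.3) and the contributions of $|Df|^3$ and $|f||Df|^2$. The divergence theorem for $wr^{-m}H\,ax$ has no boundary term, again by (6.1). It gives
$$\Big|\int(\dot wH+2wE)\mu\,d\nu\Big|\le C\int r|w|H\,d\nu.\tag{7.6}$$
Taking $w=\eta^2$ in (7.5), we also obtain
$$\int\eta^2D\,d\nu\le C\int(\eta^2+\dot\eta^2)H\,d\nu+\mathrm{Err}(\eta^2).\tag{7.7}$$

*Step 3: the weighted estimate.* Let
$$W=e^{2\tau(\psi(t_3)-\psi(t))},\qquad q=kW-\dot W=(k+2\tau\dot\psi)W.$$
Then $q\ge\tau W$. For $r_0$ small,
$$\frac{d^2}{dt^2}\log q=\frac{2\tau}{t^2}+O(|t|^{-3})\ge\frac\tau{t^2}.\tag{7.8}$$
Choose a cutoff $\chi$ equal to $1$ on $[t_1-\delta,t_3-5\delta]$ and supported in $[t_1-2\delta,t_3-4\delta]$, with $j$-th derivative bounded by $C_j\delta^{-j}$. Since $\tau\delta\le1$, we have $W\le Ch^{-4\sigma}$ on $\operatorname{spt}\chi$, and $W\le C$ on the outer transition interval.

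We claim that
$$\int_{\operatorname{spt}\dot\chi}W(H+D)\,d\nu\le L^Ch^2.\tag{7.9}$$
On the outer interval this follows from (7.2). On the inner one use (7.3), and (7.7) with $\eta$ supported in $(t_1-3\delta,t_1)$. Since $4\sigma<\sigma_0$, every term $\mathrm{Err}$ below is at most $h^2$. By (7.9), every term containing a derivative of $\chi$ is at most $L^Ch^2$.

Add (7.4) with weight $w=\chi^2W$ to (7.5) with weight $-\dot w/2$. The terms in $D$ on the left cancel, and we get
$$\int\chi^2\big(qG+\tfrac12\dot qE\big)\mu\,d\nu\le C\int r\chi^2W(D+\tau^2H)\,d\nu+L^Ch^2.\tag{7.10}$$
Since $E^2\le HG$, we have $qG+\dot qE+\dot q^2H/(4q)\ge0$. Hence
$$qG+\tfrac12\dot qE\ge-\tfrac12\dot qE-\frac{\dot q^2}{4q}H.$$
Apply (7.6) with weight $\chi^2\dot q$ to the first term on the right. Its errors are of the kind already present in (7.10). So (7.10) remains true with its left side replaced by
$$\frac14\int\chi^2\Big(\ddot q-\frac{\dot q^2}q\Big)H\mu\,d\nu,$$
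which by (7.8) is at least $c\tau^2\int t^{-2}\chi^2WH\,d\nu$. On the right side of (7.10) use (7.7) with $\eta=\chi\sqrt{rW}$. We arrive at
$$\tau^2\int t^{-2}\chi^2WH\,d\nu\le C\tau^2\int r\chi^2WH\,d\nu+L^Ch^2.$$
For $r_0$ small, $Cr\le\frac12t^{-2}$, and the first term on the right is absorbed. Since $|t|\le L$,
$$\int\chi^2WH\,d\nu\le L^Ch^2.$$

*Step 4: conclusion.* For $t\le t_2+\delta$ we have $W\ge ch^{-2\sigma}$. Using also (7.2), (7.3) and the symmetry of $S$, we find
$$\int_{\{|x|<e^\delta r_2\}}|v|^2\,d\|S\|\le L^Ch^{2+2\sigma}r_2^m.$$
Theorem 5.2(ii), applied at radius $e^\delta r_2$, gives $|v|\le L^Ch^{1+\sigma}$ on the support over $B_{r_2}$. ∎

### 7.3. Proof of Theorem 7.1

Parametrize small radii by $s=-\psi(\log r)$, and for large $L$ put
$$\mathfrak s(L)=\inf\{s:\ \mathbf h_*(r(s))\le e^{-L}\}.$$
This function is nondecreasing. It tends to infinity because $\mathbf h_*>0$, and it is $o(L)$ because $\mathbf h_*=O(r^\infty)$.

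Apply Proposition 7.3 with
$$s_3=\mathfrak s(L)+\frac1L,\qquad s_1=\mathfrak s((1+2\sigma)L)+\frac2L,\qquad s_2=\frac{s_1+s_3}2,\qquad\tau=\frac{2\sigma L}{s_1-s_3}.$$
Its hypotheses hold for large $L$, since $s_1-s_3\ge1/L$ and $s_1=o(L)$. Therefore, for $L\ge L_0$,
$$\mathfrak s\big((1+\sigma)L-C\log L\big)\le\frac{\mathfrak s(L)+\mathfrak s((1+2\sigma)L)}2+\frac2L.\tag{7.11}$$

This approximate convexity is impossible for an unbounded sublinear function. Indeed, for $\epsilon>0$ let
$$\zeta(L)=\epsilon(L+\sqrt L)-1/\sqrt L.$$
Since $\mathfrak s-\zeta\to-\infty$, we can choose $L_*$ at which $\mathfrak s-\zeta$ is within $1/L_*$ of its supremum over $[L_0,\infty)$. Since $\mathfrak s$ is unbounded, $L_*\to\infty$ as $\epsilon\to0$. Write $L_*=(1+\sigma)L-C\log L$. Then (7.11) gives
$$\zeta(L_*)-\frac{\zeta(L)+\zeta((1+2\sigma)L)}2\le\frac3L.$$
By the concavity of $\sqrt L$ and $-1/\sqrt L$, the left side is at least
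$$c\big(\epsilon\sqrt L+L^{-1/2}\big)-C\big(\epsilon+L^{-3/2}\big)\log L.$$
This is a contradiction for large $L$. ∎

## 8. Blow-up and proof of Theorem 1.4

Let $p$ be singular and $\Gamma>1$. We call a radius $r$ *$\Gamma$-good* at $p$ if $\mathbf h(r)\le\Gamma\,\mathbf h(r/32)$.

For $N$ and $J$ as in Theorem 7.1, the nonnegative numbers $\log_2\big(\mathbf h(2^{-j})/\mathbf h(2^{-j-5})\big)$ with $j\le J-5$ have sum at most $5NJ$. Hence
$$\liminf_{J\to\infty}\frac{\#\{j\le J:\ 2^{-j}\text{ is not }\Gamma\text{-good}\}}J\le\frac{5N}{\log_2\Gamma}.\tag{8.1}$$

**Proposition 8.1.** *Let $p$ be singular, let $r_k\downarrow0$ be $\Gamma$-good at $p$, and set*
$$X_k=\{z\in\overline{\mathbf B}_{1/32}:\ x_m=0,\ \Theta(r_kz)\ge\Theta(p)-1/k\}.$$
*Then $m\ge3$. Moreover, along a subsequence, $\mathcal H^s_\infty(X_k)\to0$ for every $s>m-3$.*

### 8.1. Proof of Proposition 8.1

For the last claim it suffices to show that all limit points of the sets $X_k$ lie in a compact set of dimension at most $m-3$. Pass to a subsequence with $T_{r_k}\to T_0$. If $T_0$ is not flat, the limit points lie in $V(T_0)$, and Proposition 3.3 gives both conclusions.

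Otherwise we may assume $T_0=Q[\![\pi_0]\!]$. Apply Lemma 7.2 and then Theorem 6.4 with $\delta=\frac14$. We obtain minimal graphs $\varphi'_k$ which satisfy Assumption 6.2 at radius $r_k/4$, with $\varepsilon_k\to0$. The corresponding currents $S_k$ have height at most
$$h_k=C\,\mathbf h(r_k)/r_k\to0,$$
and the averages of their slices are $O(h_k^2)$ in $L^1$.

By Theorem 6.3 we can apply Theorem 5.3. Let $u$ be the limit. By Theorem 5.3(i), $u$ is even in $x_m$ and has zero average.

If $u\equiv Q[\![0]\!]$, Theorem 5.3(ii) shows that $S_k$ has height $o(h_k)$ over $\overline B_{1/8}$. Using $\varphi'_k$ in the definition of $\mathbf h(r_k/32)$, we would get $\mathbf h(r_k/32)=o(\mathbf h(r_k))$. This is impossible because $r_k$ is $\Gamma$-good. So Theorem 4.1 applies to $u$.

Let $z_k\in X_k$ converge along a subsequence. The limit has the form $(x_0/4,0)$ with $x_0\in\overline B_{1/8}\cap\{x_m=0\}$. At the corresponding points, the upper densities of $S_k$ are at least $Q-o(1)$. By Theorem 5.3(ii), $u(x_0)=Q[\![v_0]\!]$ for some $v_0$, and $v_0=0$ because the average vanishes. Thus $x_0\in\mathcal Z(u)\cap\overline B_{1/8}$.

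Taking $z_k=0$ shows that $\mathcal Z(u)\ne\emptyset$. Theorem 4.1 now gives $m\ge3$ and the dimension bound. ∎

### 8.2. Proof of Theorem 1.4

By (8.1), each singular point has arbitrarily small $\Gamma$-good radii for some $\Gamma$. For $m=2$ this contradicts Proposition 8.1, so $\operatorname{Sing}_b(T)=\emptyset$.

Let $m\ge3$, and fix $s>m-3$ and $\eta>0$. For each singular $p$ choose $\Gamma(p)$ so that the right side of (8.1) is less than $\eta$. Work in a small chart of $\partial\Sigma$, of dimension $d=m+n-1$, with half-open dyadic cubes $L$ of side $\ell(L)$. There is $j_0$ such that, for large $j$, the cube of side $2^{-j-j_0}$ containing $p$ lies in the ball of radius $2^{-j}/32$ of the Fermi coordinates at $p$.

Call a cube $L$ *thin* for a set $X$ if $X\cap L$ can be covered by disjoint dyadic cubes $L'\subsetneq L$ with
$$\sum\ell(L')^s\le\ell(L)^s.$$
By Proposition 8.1, argued by contradiction, each singular $p$ has an integer $i(p)$ with the following property. If $j\ge i(p)$ and $2^{-j}$ is $\Gamma(p)$-good at $p$, then the cube of side $2^{-j-j_0}$ containing $p$ is thin for $\{\Theta\ge\Theta(p)-1/i(p)\}$.

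Thus $\operatorname{Sing}_b(T)$ is a countable union of sets of the form
$$X=\{p\in L_0\cap\operatorname{Sing}_b(T):\ i(p)=i,\ l/i\le\Theta(p)<(l+1)/i\},$$
where $L_0$ is a dyadic cube and $i,l$ are integers. For each $p\in X$, the cube of side $2^{-j}$ containing $p$ is thin for $X$, except for a set of $j$ of lower density less than $\eta$.

Build a tree with root $L_0$. The children of a thin cube are the cubes of a cover as above. The children of any other cube are its $2^d$ dyadic subcubes of half the side. Let $b(L)$ be the number of strict ancestors of $L$ in the tree that are not thin, and give $L$ the weight
$$\ell(L)^s\,2^{-d\,b(L)}.$$
The total weight of the children of a cube is at most its own weight. So every disjoint family in the tree has total weight at most $\ell(L_0)^s$.

Let $\mathscr D_J$ consist of the cubes of the tree with $\ell(L)\le2^{-J}$ and $b(L)\le\eta J$ whose parent has side larger than $2^{-J}$. These cubes are disjoint. Therefore
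$$\sum_{L\in\mathscr D_J}\ell(L)^{s+2d\eta}\le2^{-2d\eta J}\,2^{d\eta J}\,\ell(L_0)^s=2^{-d\eta J}\ell(L_0)^s.$$
Each $p\in X$ is covered by $\mathscr D_J$ for infinitely many $J$, and the right side is summable in $J$. Hence $\mathcal H^{s+2d\eta}(X)=0$. Since $s>m-3$ and $\eta>0$ were arbitrary, $\operatorname{Sing}_b(T)$ has dimension at most $m-3$. ∎
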